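\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\title{Existence of $G_2$-instantons on closed $7$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a closed $7$-manifold with $b_1(X)=0$ and $G$ a compact, simple, simply connected Lie group. We prove that the coclosed $G_2$-structures on $X$ which carry an unobstructed $G_2$-instanton with holonomy $G$ form a $C^0$-open and dense set. The charge of the instanton can be any sufficiently large class in an explicit cone. Near a structure which is not tamed, such as a nearly parallel one, there is no restriction on the charge and no bound on the energy. As a consequence, every $SU(m)$-bundle, $m\geq 3$, over a closed, simply connected, spin $7$-manifold carries an irreducible $G_2$-instanton for some coclosed $G_2$-structure.
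\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A $G_2$-structure on a $7$-manifold singles out a first order equation for connections, whose solutions are the $G_2$-instantons. Donaldson and Thomas \cite{DT} proposed to count them, and Donaldson and Segal \cite{DS} suggested doing so for a class of coclosed structures much larger than the torsion free one. It is therefore basic to ask which bundles carry any solutions.

Apart from connections induced from the tangent bundle, the non-Abelian examples on closed manifolds in the literature come from special features of the manifold. These include orbifold resolutions \cite{W13,Pl}, twisted connected sums \cite{SW,MNS}, fibrations \cite{Wa} and symmetry. On Aloff-Wallach spaces, Ball and Oliveira \cite{BO} found that irreducible invariant $SO(3)$-instantons live on very few bundles, and that they appear and disappear as the coclosed structure varies. Walpuski's gluing theorem \cite{W17} applies to general $G_2$-manifolds, but it takes as input an acyclic instanton, an associative submanifold and a Fueter section. In dimension four, by contrast, Taubes \cite{Ta} proved that all $SU(2)$-bundles of large charge carry instantons.

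In this paper we prove a theorem of Taubes' type in dimension seven, for every simple, simply connected gauge group. The price is a $C^0$-small change of the $G_2$-structure. The same price is paid for the almost complex structure in Donaldson's existence theorem for pseudoholomorphic curves \cite{Do}.

\subsection{Preliminaries}

Throughout, $X$ is a closed, connected, oriented $7$-manifold. A $G_2$-structure $\varphi$ is determined by its $4$-form $\psi=*\varphi$, and is coclosed if $d\psi=0$. We refer to $\psi$ as the structure. Any closed $4$-form sufficiently $C^0$-close to a coclosed structure is again one. A connection $A$ is a $G_2$-instanton if
$$F_A\wedge\psi=0,$$
and it is unobstructed if $H^1_A=\{a:\psi\wedge d_Aa=0\}/\operatorname{im}d_A$ vanishes.

Let $G$ be compact, simple and simply connected, and let $\rho_0:SU(2)\to G$ be the homomorphism given by the highest root. The charge of a $G$-bundle is the characteristic class in $H^4(X,\Z)$ which equals $c_2$ on bundles induced by $\rho_0$.

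We say that a closed $3$-form $\phi$ tames $\psi$ if it is positive on every oriented associative plane; compare \cite{DS,Jo}. Set
$$\mathcal N=\{c\in H^4(X,\R):\ [\phi]\cdot c\geq0\ \text{ for all $\phi$ taming $\psi$}\}.$$
Averaging over associative planes gives $[\phi]\cdot[\psi]>0$ for each taming form. Hence $[\psi]\in\mathcal N$, and an exact $\psi$ is never tamed.

\subsection{Summary of the main results}

\begin{theorem}\label{thm:main}
Let $b_1(X)=0$, let $\psi$ be a coclosed $G_2$-structure, $G$ as above and $\epsilon>0$. There is an open convex cone $\mathcal C\subset H^4(X,\R)$ containing $\mathcal N\setminus\{0\}$ such that all but finitely many $c\in H^4(X,\Z)$ with real image in $\mathcal C$ have the following property. For each $n$ there are a $G$-bundle $P$ of charge $c$ and a smooth coclosed $G_2$-structure $\psi'$, with
$$[\psi']=[\psi],\qquad \|\psi'-\psi\|_{C^0}<\epsilon,$$
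for which $P$ carries $n$ inequivalent, unobstructed $G_2$-instantons with holonomy $G$. Moreover:
\begin{enumerate}
\item If $\psi$ is not tamed, then every $c\in H^4(X,\Z)$ has this property, and the Yang-Mills energy of the instantons can be made arbitrarily large.
\item Suppose that $X$ is simply connected, and either $G$ is not one of the groups $Sp(m)$, $m\geq1$, or $H_2(X,\Z_2)=0$. Then $P$ can be any bundle of charge $c$.
\end{enumerate}
\end{theorem}

We stress that the theorem does not produce instantons for $\psi$ itself, and gives no control on the derivatives of $\psi'-\psi$. However, the instantons it produces are stable under perturbation, which leads to

\begin{corollary}\label{cor:dense}
Let $b_1(X)=0$ and fix $G$ and $n$. In each cohomology class, the coclosed $G_2$-structures with at least $n$ inequivalent, unobstructed $G_2$-instantons of holonomy $G$ form a $C^0$-open and dense subset.
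\end{corollary}

If the structure may be chosen freely, the condition on the charge disappears.

\begin{corollary}\label{cor:all}
Let $X$ be spin, with $X$ and $G$ as in the second item of theorem \ref{thm:main}. Then every $G$-bundle over $X$ carries an unobstructed $G_2$-instanton with holonomy $G$ for some coclosed $G_2$-structure.
\end{corollary}

In section \ref{sec:proofs} we apply these results to manifolds with holonomy $G_2$ and to Aloff-Wallach spaces.

The instantons concentrate along several $3$-dimensional submanifolds $Y_j$, each carrying its own $SU(2)\subset G$. After the preparations of section \ref{sec:gauge}, we construct the $Y_j$ in section \ref{sec:assoc}, with all their tangent planes almost associative. This uses the duality method of Sullivan \cite{Su} and Harvey-Lawson \cite{HL}, and a general position argument in the spirit of Thurston's jiggling \cite{Th}. Related constructions, which prescribe the tangent planes only in measure, are in \cite{BI,DLY}.

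In section \ref{sec:adapted} we put $\psi$ in a normal form near the $Y_j$. The main point is that the interaction between different components can be prescribed freely. This is what holds the subgroups $SU(2)$ in a position where they generate $G$.

In section \ref{sec:gluing} we glue. The reduction to an equation for centres, scales and framings follows Taubes \cite{Ta}, and the role of the Fueter operator was found in \cite{DS,Ha,W17}. The theorem of \cite{W17} does not apply to our trivial background connection, so we give the analysis in full.

\section{Gauge theory and coclosed $G_2$-structures}\label{sec:gauge}

We recall the deformation theory in \ref{ss:def}. In \ref{ss:abelian} we introduce the pairing which will measure the interaction between the $Y_j$. Then \ref{ss:R4} collects what we need about instantons on $\R^4$.

\subsection{Deformation theory}\label{ss:def}

Given a coclosed $\psi$ and any auxiliary metric, define on $\Omega^0(\fg_P)\oplus\Omega^1(\fg_P)$
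$$L_{A,\psi}(\xi,a)=\big(d_A^*a,\ d_A\xi+*(\psi\wedge d_Aa)\big).$$
This operator is elliptic and formally self-adjoint, and is of Dirac type for the metric of $\psi$. The Bianchi identity makes $*(\psi\wedge F_A)$ orthogonal to $d_A\xi$ in $L^2$, so
\begin{equation}\label{eq:monopole}
*(\psi\wedge F_A)+d_A\xi=0\quad\Longrightarrow\quad \psi\wedge F_A=0,\ \ d_A\xi=0 .
\end{equation}
For an instanton, $\ker L_{A,\psi}\cong\ker d_A\oplus H^1_A$.

\begin{lemma}\label{lem:persist}
An unobstructed $G_2$-instanton with holonomy $G$ deforms to another such instanton under any $C^0$-small closed perturbation of $\psi$.
\end{lemma}
\begin{proof}
The map $(\psi',\xi,a)\mapsto(d_A^*a,\,*(\psi'\wedge F_{A+a})+d_{A+a}\xi)$ is smooth from $C^0\times W^{1,8}$ to $L^8$, and its derivative in $(\xi,a)$ is invertible. Apply the implicit function theorem, elliptic regularity and (\ref{eq:monopole}). Invertibility of the derivative is an open condition. So is full holonomy: the orthogonal projections onto the holonomy algebras are parallel, and hence subconverge to a parallel projection whose image contains the values of $F_A$.
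\end{proof}

Write $L_\psi$ for the operator of the trivial real line bundle, and call $\psi$ \emph{nondegenerate} if $\ker L_\psi$ consists of the constant functions. We shall twice use the following observation.

\medskip
\noindent$(*)$ \emph{If $L+t\dot L$ is a family of self-adjoint elliptic operators and $\langle\dot Lu,u\rangle\neq0$ for some $u\in\ker L$, then the kernel has smaller dimension for small $t\neq0$.}
\medskip

\noindent Otherwise $u$ would be a limit of elements $u_t\in\ker(L+t\dot L)$, and these satisfy $\langle\dot Lu_t,u\rangle=0$.

\begin{lemma}\label{lem:nondeg}
If $b_1(X)=0$, then $\psi$ can be made nondegenerate by an arbitrarily small exact perturbation supported away from a given point.
\end{lemma}
\begin{proof}
A nonzero $1$-form $b\in\ker L_\psi$ has $0\neq db\in\Omega^2_{14}$. For the variation $d(\chi\varphi)$ of $\psi$, with the auxiliary metric fixed,
$$\langle\dot Lb,b\rangle=\pm\int\chi\, db\wedge db\wedge\varphi=\mp\int\chi|db|^2 .$$
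Choose $\chi$ to make this nonzero, apply $(*)$ and repeat.
\end{proof}

\subsection{Abelian $G_2$-instantons with sources}\label{ss:abelian}

Let $\psi$ be nondegenerate. A closed $2$-form $\beta$ on a closed oriented $3$-dimensional submanifold $Y$ defines a coclosed $1$-form with measure coefficients, by $\langle J_\beta,b\rangle=\int_Yb\wedge\beta$. For $\beta,\beta'$ on disjoint submanifolds $Y,Y'$ put
$$B_\psi(\beta,\beta')=\langle J_\beta,L_\psi^{-1}J_{\beta'}\rangle .$$
This is symmetric and is given by a smooth kernel on $Y\times Y'$. It does not depend on the auxiliary metric, since $L_\psi^{-1}J_{\beta'}$ does so only through an exact form.

\begin{lemma}\label{lem:thin}
There is a universal $\epsilon_0>0$ with the following property. Let $\psi_m$ be closed, possibly complex, $4$-forms with $|\psi_m-\psi|\leq\epsilon_0$, which agree with $\psi$ outside sets of volume tending to zero. Then $\psi_m$ is nondegenerate for large $m$, and $B_{\psi_m}(\beta,\beta')\to B_\psi(\beta,\beta')$.
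\end{lemma}
\begin{proof}
Use the metric of $\psi$. For $8/7\leq q\leq8$ we have
$$\|u\|_{W^{1,q}}\leq C_0\|L_\psi u\|_{L^q}+C\|u\|_{L^q}$$
with $C_0$ universal. So for small $\epsilon_0$ the operators $L_m=L_{\psi_m}$ satisfy such estimates uniformly. They are symmetric, and $L_mu\to L_\psi u$ in $L^8$ for smooth $u$. By Rellich's lemma they are therefore invertible modulo constants for large $m$, with uniformly bounded inverses $L^8\to W^{1,8}\subset C^0$.

By duality $L_m^{-1}J_{\beta'}$ is bounded in $L^{8/7}$, and it converges weakly to $L_\psi^{-1}J_{\beta'}$. The local form of the estimates bounds it in $W^{1,8}$ near $Y$, so the convergence is uniform there.
\end{proof}

On $\R^4$, with coordinate $y$, let $\omega_a=dy^{0a}+dy^{bc}$. Here and below $(abc)$ is a cyclic permutation of $(123)$. The standard structure on $\R^3\times\R^4$ is $\vol_4-\sum dx^{bc}\wedge\omega_a$.

\begin{lemma}\label{lem:flat}
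Suppose $\psi$ is standard in a chart containing a closed disc $\Delta\times\{0\}$. Let $v,v'$ be divergence free fields supported inside $\Delta$. Regard $\gamma=\iota_v\vol_3$ and $\gamma'=\iota_{v'}\vol_3$ as forms on $\Delta\times\{y\}$ and $\Delta\times\{y'\}$. Then, for a universal $c_0>0$,
$$|y-y'|^2B_\psi(\gamma,\gamma')\longrightarrow c_0\int_\Delta\langle v,\curl v'\rangle\qquad\text{as } y,y'\to0 .$$
\end{lemma}
\begin{proof}
In the chart $L_\psi^2$ is the Laplacian. Up to a uniformly bounded term, $L_\psi^{-1}J_{\gamma'}$ is thus $L_\psi$ applied to the Newtonian potential of $J_{\gamma'}$. The $\R^3$-component of this is the curl in $x$ of the potential. So, up to $O(1)$, the pairing is a fixed positive multiple of
$$\iint\langle v(x),\curl v'(x')\rangle\,\big(|x-x'|^2+|y-y'|^2\big)^{-5/2}dx\,dx' .$$
After multiplication by $|y-y'|^2$, the kernel is a fixed multiple of an approximate identity on $\R^3$.
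\end{proof}

\subsection{Instantons of charge one on $\R^4$}\label{ss:R4}

Let $T_a$ be a basis of $\mathfrak{su}(2)$ with $[T_a,T_b]=2T_c$. Let $\cR$ be the conjugacy class of $\rho_0$ among homomorphisms $\mathfrak{su}(2)\to\fg$. (For $G=SU(3)$ this is the Aloff-Wallach space $X_{1,1}$.) In the singular gauge, the anti-self-dual instanton with centre $0$, scale $\lambda$ and framing $\rho\in\cR$ is
$$I=-\lambda^2\varrho\sum_a\alpha_a\otimes\rho T_a,\qquad \alpha_a=\frac{\iota_y\omega_a}{|y|^4},\qquad \varrho=\frac{|y|^2}{\lambda^2+|y|^2}.$$
Let $D$ be the Dirac operator formed from $d_I^*\oplus\sqrt2d_I^+$ and its adjoint. It acts on pairs $u=(q,b)$ with $q\in\Omega^0\oplus\Omega^+$ and $b\in\Omega^1$. For compactly supported $u$ the Weitzenb\"ock formulae give, in $L^2$ norms,
\begin{equation}\label{eq:weitz}
\|\nabla_Iq\|\leq\|Du\|,\qquad\|\nabla_Iu\|^2\leq\|Du\|^2+C\int|F_I||u|^2 .
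\end{equation}

The decaying solutions of $Du=0$ are $1$-forms. They make up the tangent space $\cH$ of the framed moduli space $\R^4\times\R^+\times\cR$; see \cite{AHS} and \cite[section 3]{W17}. Explicitly, $\cH$ is the orthogonal sum of two spaces:
\begin{itemize}
\item the space $\cH'$ of forms $\iota_vF_I$, where $v$ generates translations and dilations;
\item the space of forms $d_I\xi_S$, $S\in\fg$. Here $\xi_S=S_0+\varrho^{1/2}S_{1/2}+\varrho S_1$ is the harmonic section with limit $S$, and $S_\ell$ is the component of spin $\ell$ under $\rho$.
\end{itemize}
Every $b\in\cH$ satisfies $|\nabla_I^kb|\leq C_k\lambda(\lambda+|y|)^{-3-k}\|b\|$, and $\|d_I\xi_S\|$ is comparable to $\lambda|[S,\rho]|$. The space $\cH$ is invariant under the anticommuting complex structures $I_a=*(\omega_a\wedge\cdot)$.

Let $\Pi$ be the projection onto $\cH$ which is orthogonal for the inner product of $L^2(B_\lambda)$. Then, for compactly supported $u$,
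\begin{equation}\label{eq:fibre}
\|\nabla_I(u-\Pi u)\|\leq C\|Du\| .
\end{equation}
Indeed, take $\lambda=1$ by scaling. The last term in (\ref{eq:weitz}) is compact on the completion for $\|\nabla_I\cdot\|$, which embeds in $L^4$. So on this completion $D$ has closed range and kernel $\cH$.

The next two lemmas provide the functions which will fix the parameters of the glued instantons. For $Q\in C_c^\infty(\R^4)$, regard $w_Q=\int Q|F_I|^2$ as a function of the centre and scale of $I$.

\begin{lemma}\label{lem:Q}
Given $n$, there are a finite dimensional $\mathcal Q\subset C_c^\infty(\R^4)$ and $Q^*\in\mathcal Q$ such that $w_{Q^*}$ has $n$ nondegenerate critical points, at each of which $Q\mapsto dw_Q$ is onto. Their scales can be taken arbitrarily close to $1$.
\end{lemma}
\begin{proof}
The energy density is the Poisson kernel of hyperbolic $5$-space. In hyperboloid coordinates $z\in\R^5$, centred at the unit instanton, it is a constant multiple of
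$$\big(\sqrt{1+|z|^2}-z\cdot\theta\big)^{-4}d\theta=\big(1+4z\cdot\theta+10(z\cdot\theta)^2-2|z|^2+O(|z|^3)\big)d\theta,\qquad\theta\in S^4 .$$
The coefficients are the spherical harmonics of degrees $1$ and $2$. So the gradient and the trace-free Hessian of $w_Q$ at $z=0$ can be prescribed at will. Taking gradient $0$ and Hessian $\mathrm{diag}(1,1,1,1,-4)$ settles the case $n=1$. In general, add up $n$ widely separated translates.
\end{proof}

Let $\mathcal M$ be the space of arrays $M^{ij}_{ab}=M^{ji}_{ba}$, with $1\leq i\neq j\leq N$ and $1\leq a,b\leq3$. Define a $G$-invariant function on $\cR^N$ by
$$W_M(\rho_1,\dots,\rho_N)=\sum_{i\neq j}\sum_{a,b}M^{ij}_{ab}\langle\rho_iT_a,\rho_jT_b\rangle .$$

\begin{lemma}\label{lem:W}
There are $N=N(G)\geq2$ and a nonempty open cone $\mathcal M^+\subset\mathcal M$ with the following property. For $M\in\mathcal M^+$ the function $W_M$ has a critical point at which the $\rho_jT_a$ span $\fg$, the Hessian on $\cR^N/G$ is nondegenerate, and $M'\mapsto dW_{M'}$ maps onto the cotangent space of $\cR^N/G$.
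\end{lemma}
\begin{proof}
The group $G'\subset GL(\fg)$ preserving $\cR$ is compact and contains $\mathrm{Ad}\,G$. It preserves the $G$-invariant measure on $\cR$, and hence the tensors
$$\int_\cR\sum_a\rho T_a\otimes\rho T_a,\qquad\int_\cR\rho T_1\wedge\rho T_2\wedge\rho T_3 .$$
As $\fg$ is simple, these are nonzero multiples of the inner product and of the Cartan $3$-form. Thus $G'\subset\mathrm{Aut}(\fg)$. It follows that an endomorphism $S$ of $\fg$ with $S\circ\rho\in T_\rho\cR$ for all $\rho$ lies in $\mathrm{ad}\,\fg$. These conditions on $S$ are linear, so finitely many points $\rho_1,\dots,\rho_N$ suffice. We may suppose that the map $\mathsf T:\R^{3N}\to\fg$ given by the $\rho_jT_a$ is onto. Then $G$ modulo its centre acts freely near $\mathsf T\in\cR^N$.

A tangent vector $\dot{\mathsf T}$ vanishing on $\ker\mathsf T$ is of the form $S\mathsf T$, and so is tangent to the $G$-orbit. As with stress matrices in rigidity theory \cite{Co}, let $M$ be the orthogonal projection onto $\ker\mathsf T$. Its diagonal blocks contribute a constant to $|\mathsf T'M|^2$, so $W_M(\mathsf T')=|\mathsf T'M|^2+\text{const}$. Hence the orbit of $\mathsf T$ is a nondegenerate minimum.

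Finally, if all $dW_{M'}$ vanish on $\dot{\mathsf T}$, then $\dot{\mathsf T}^*\mathsf T+\mathsf T^*\dot{\mathsf T}=0$. Since $\mathsf T^*$ is injective, $\dot{\mathsf T}$ again vanishes on $\ker\mathsf T$. All three properties survive small changes and rescalings of $M$.
\end{proof}

\section{Almost associative submanifolds}\label{sec:assoc}

We identify oriented $3$-planes with unit simple $3$-vectors. A plane is \emph{$\epsilon$-associative} if it is within $\epsilon$ of an associative one, and an immersion is $\epsilon$-associative if all its tangent planes are. This section provides the loci along which our instantons will concentrate.

\begin{proposition}\label{prop:assoc}
Given $\psi$, $\epsilon$ and $N$, there is an open convex cone $\mathcal C\supset\mathcal N\setminus\{0\}$ such that all but finitely many integral classes in $\mathcal C$ are Poincar\'e dual to a sum $[Y_1]+\dots+[Y_N]$. Here the $Y_j$ are closed, connected, immersed $\epsilon$-associatives containing a common $3$-disc. If $\psi$ is not tamed, this holds for all integral classes, with $\sum\vol(Y_j)$ arbitrarily large.
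\end{proposition}

We pass from classes to positive forms in \ref{ss:forms}, to positive simplicial cycles in \ref{ss:cycles}, and to manifolds in \ref{ss:smooth}.

\subsection{Positive forms}\label{ss:forms}

Let $\pi:Z\to X$ be the bundle of associative planes, with fibre $G_2/SO(4)$. Identify $4$-forms $\Theta$ with $3$-vectors by $\phi\wedge\Theta=\phi(\Theta)\vol$. Then $\psi$ is $7$ times the barycentre of $Z_x$. For small $\eta>0$ let $\cK_\eta$ be, in each fibre, the cone over the open $\eta$-neighbourhood of the convex hull of $Z_x$. The classes of smooth closed sections of $\cK_\eta$ form an open convex cone $\mathcal C_\eta\subset H^4(X,\R)$.

\begin{lemma}\label{lem:HB}
We have $\mathcal N\setminus\{0\}\subset\mathcal C_\eta$. If $\psi$ is not tamed, then $\mathcal C_\eta=H^4(X,\R)$.
\end{lemma}
\begin{proof}
Let $c\notin\mathcal C_\eta$. As taming is an open condition, it is enough to find a taming form with $[\phi]\cdot c\leq0$. The Hahn-Banach theorem separates the continuous sections of $\cK_\eta$ from the smooth representatives of $c$. This gives a closed $3$-form $\phi_0$ with measure coefficients, positive on sections of $\cK_\eta$, with $[\phi_0]\cdot c\leq0$.

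Take a finite dimensional family of diffeomorphisms $\Phi_v$, with $\Phi_0=\mathrm{id}$ and each $v\mapsto\Phi_v(x)$ a submersion. Averaging $\Phi_v^*\phi_0$ against a bump function of small support gives a smooth cohomologous form $\phi_1$ which is nonnegative on $\cK_{\eta/2}$. It is nonzero, since $[\phi_1]\cdot[\psi]>0$, and it satisfies
\begin{equation}\label{eq:pos}
\phi_1(V)\geq\tfrac\eta4|\phi_1|\quad\text{for all $\tfrac\eta4$-associative planes $V$.}
\end{equation}

We claim that $\phi_1$ has full support. If not, some closed coordinate ball $B$ meets the support in exactly one point $x\in\partial B$. Every hyperplane contains an associative plane, so there is a small $\frac\eta8$-associative disc $\Delta\subset\partial B$ centred at $x$. For small $v$ the translate $\Delta+v$ has its boundary outside the support. Stokes' theorem gives $\int_{\Delta+v}\phi_1=\int_\Delta\phi_1=0$. By (\ref{eq:pos}), $\phi_1$ vanishes on all these translates, and hence near $x$. This contradiction proves the claim. Averaging once more now gives a taming form.
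\end{proof}

\begin{lemma}\label{lem:lift}
Let $\Theta$ be a smooth closed section of $\cK_\eta$. There is a smooth $3$-vector field $\Xi$ on $Z$ such that $T(\omega)=\int_Z\omega(\Xi)$ is a closed current, $T(\pi^*\phi)=\int_X\phi\wedge\Theta$, and at each $V\in Z$
$$\pi_*\Xi=m\,(V+e),\qquad m>0,\quad|e|<\eta .$$
\end{lemma}
\begin{proof}
Let $dV$ be the invariant volume form of mass one on $Z_x$. We can write $\Theta=\int_{Z_x}m(V+e)\,dV$ with smooth $m>0$ and $|e|<\eta$. At a point this follows from the definition of $\cK_\eta$. It extends to a neighbourhood by adjusting $e$, and to $X$ by a partition of unity.

The fibre has dimension $8$ and Euler characteristic $3$. So a multiple $\nu$ of the vertical Euler form is closed and has fibre integral one. On each fibre, the $\Lambda^4T_x^*X$-valued $8$-form $m(V+e)dV-\Theta\,\nu$ has integral zero. The fibrewise Green's operator gives it a primitive depending smoothly on $x$. Extend this primitive to an $11$-form $\gamma$ on $Z$, in the ideal generated by $\pi^*\Lambda^4$. The $3$-vector field dual to the closed form $\pi^*\Theta\wedge\nu+d\gamma$ has the required properties.
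\end{proof}

\subsection{Positive simplicial cycles}\label{ss:cycles}

\begin{lemma}\label{lem:complex}
For each $\epsilon>0$ there is $\eta>0$ with the following property. Given finitely many smooth closed sections $\Theta_i$ of $\cK_\eta$, there are a finite connected simplicial complex $K$ with oriented $3$-simplices, and a simplexwise smooth map $f:K\to X$, such that:
\begin{enumerate}
\item Each vertex $\alpha$ has an associative plane $V_\alpha\subset T_{f(\alpha)}X$. In normal coordinates, the $3$-simplices at $\alpha$ are small, positively oriented graphs over $V_\alpha$, of slope at most $\epsilon$ and of universally bounded shape. The edges at $\alpha$ project to arcs with distinct initial directions. Every edge lies in a $3$-simplex.
\item $f_*$ maps onto $H_3(X,\Z)$.
\item The Poincar\'e dual of each $[\Theta_i]$ is the image of a real cycle in which every $3$-simplex has a positive coefficient.
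\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{The vertices.} Using a connection, split $T_VZ$ as the sum of $V$, $V^\perp$ and the vertical space. Give $Z$ the metric
$$\delta^{-2}g_V+(\kappa\delta)^{-2}g_{V^\perp}+\delta^{-1}g_{\rm vert}.$$
We shall choose $\kappa$, then $\eta$, then $\delta$, and $o(1)$ refers to $\delta\to0$. Near $V\in Z$ take normal coordinates $(x',x'')\in V\oplus V^\perp$ on $X$ and $v$ on the fibre. In the rescaled chart $(x'/\delta,\,x''/\kappa\delta,\,v/\sqrt\delta)$ the metric converges smoothly to that of $\R^3\times\R^4\times\R^8$, uniformly in $V$. Nearby charts differ, up to $o(1)$, by isometries preserving this oriented splitting.

Take a maximal $\frac1{10}$-separated set $\{V_\alpha\}\subset Z$. The number of its points in a ball of radius $10$ is universally bounded. Move the points one at a time, each by at most $\frac1{40}$. We can keep the $\R^3$-projection of each point a universal distance away from the affine spans of the projections of any three or fewer earlier points within distance $6$. This is possible because boundedly many thin slabs do not cover a ball. Afterwards, any four points of mutual distances at most $5$ project to a tetrahedron of volume at least a universal $\theta>0$.

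\textbf{The complex.} Let $\ell_\alpha$ be smooth, equal to $-\operatorname{dist}(\cdot,V_\alpha)^2$ up to distance $2$, and at most $-4$ elsewhere. Let $K$ be the nerve of the cover by the sets $O_\alpha=\{\ell_\alpha>\max_\beta\ell_\beta-1\}$. These have radius less than $1.1$, and each point lies in at least four of them. Orient each $3$-simplex by its projection to $\R^3$. Embed $X$ in a Euclidean space, and define $f$ by affine interpolation of the points $\pi(V_\alpha)$, followed by nearest point projection.

In the rescaled chart the $3$-simplices are graphs of slope at most $C/\theta$. Their true slope is thus at most $C\kappa/\theta$, and the first item holds for small $\kappa$. A partition of unity gives a map $Z\to K$ whose composition with $f$ is close, hence homotopic, to $\pi$. As $G_2$ is $2$-connected, $\pi$ has a section over the $3$-skeleton of $X$. This proves the second item.

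\textbf{The cycles.} Let $H$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, with $H'>0$ in between. For $\sigma=(\alpha_0,\dots,\alpha_k)$ put
$$\mu_\sigma=\int_\R\prod_{\alpha\in\sigma}H'(s-\ell_\alpha)\prod_{\beta\notin\sigma}H(s-\ell_\beta)\,ds,\qquad\Omega_\sigma=\mu_\sigma\bigwedge_{i=1}^kd(\ell_{\alpha_i}-\ell_{\alpha_0}).$$
The form $\Omega_\sigma$ is alternating in $\sigma$, and $\mu_\sigma$ is positive exactly on $\bigcap_iO_{\alpha_i}$. Moreover,
\begin{equation}\label{eq:chain}
\sum_\alpha\Omega_\alpha=1,\qquad d\Omega_\sigma=\sum_{\beta\notin\sigma}\Omega_{\beta\sigma}.
\end{equation}
The first identity is the integral of $\frac d{ds}\prod_\beta H(s-\ell_\beta)$. For the second, substitute $s=s'+\ell_{\alpha_0}$ and differentiate; the derivatives of the factors $H'$ are killed by the wedge product.

Let $T$ be the lift of $\Theta=\Theta_i$ given by lemma \ref{lem:lift}. By (\ref{eq:chain}), $z=\sum_{\dim\sigma=3}T(\Omega_\sigma)\,\sigma$ is a cycle. In the rescaled chart,
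$$\delta^3\Xi/m=\partial_1\wedge\partial_2\wedge\partial_3+O(\eta\kappa^{-3})+o(1),$$
since each vertical factor gains $\sqrt\delta$. Also $d(\ell_{\alpha_i}-\ell_{\alpha_0})=2\langle V_{\alpha_i}-V_{\alpha_0},\cdot\rangle+o(1)$, where $V_\alpha$ is viewed as a point of the chart. If $\eta\ll\theta\kappa^3$ and $\delta$ is small, $\Omega_\sigma(\Xi)$ is therefore a positive multiple of $\mu_\sigma$. So all coefficients of $z$ are positive.

To identify the class of $z$, let $\phi$ be a closed $3$-form on $X$. Integrating $\phi$ over the simplices with vertices $\pi(V),f(\alpha_0),\dots,f(\alpha_k)$ defines a $(2-k)$-form $\phi_\sigma$ in the variable $V$, near the support of $\Omega_\sigma$. Stokes' theorem and (\ref{eq:chain}) give
$$d\sum_{\dim\sigma\leq2}\Omega_\sigma\wedge\phi_\sigma=\sum_{\dim\sigma=3}\Omega_\sigma\int_\sigma f^*\phi\ -\ \pi^*\phi .$$
Applying $T$ shows that $\int_zf^*\phi=\int_X\phi\wedge\Theta$.
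\end{proof}

\subsection{Smoothing}\label{ss:smooth}

\begin{lemma}\label{lem:smooth}
Let $z$ be an integral cycle in $K$ with all coefficients positive. Then $f_*[z]$ is represented by a closed, connected, immersed $C\epsilon$-associative, with $C$ universal. It contains a fixed central disc of each $3$-simplex, as many times as the coefficient of that simplex.
\end{lemma}
\begin{proof}
\textbf{Step 1: removing creases.} We deform $f$ on the $3$-skeleton, by induction on $\dim\tau=0,1,2$. The aim is that near $f(\tau)$ all adjacent $3$-simplices lie in one smooth $3$-dimensional germ $D_\tau$, which agrees with $D_{\tau'}$ near each face $\tau'$ of $\tau$.

In the coordinates at a vertex of $\tau$, the adjacent simplices are graphs of functions $g_\sigma$. These agree on the projection $\bar\tau$ of $f(\tau)$. Patch a smooth extension of one $g_\sigma$ to the germs already chosen near $\partial\tau$. Call the result $g_\tau$, and its graph $D_\tau$. The patched functions agree on $\bar\tau$, so $g_\tau$ has slope $O(\epsilon)$ near $\bar\tau$.

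Now replace each $g_\sigma$ by $g_\tau+\chi(g_\sigma-g_\tau)$. Here $\chi$ vanishes near $\bar\tau$, equals $1$ beyond distance $r$, and has $|d\chi|\leq2/r$. Since $|g_\sigma-g_\tau|\leq C\epsilon\operatorname{dist}(\cdot,\bar\tau)$, the slopes remain $O(\epsilon)$. Nothing changes near $\partial\tau$, so for small $r$ the other faces are unaffected.

\textbf{Step 2: making a manifold.} Take as many copies of each $3$-simplex as its coefficient. Glue their faces in pairs with opposite induced orientations. Two glued simplices lie on opposite sides of their common face in $D_\tau$, so the result is smoothly immersed away from its edges. Choose small balls $B_\alpha\subset D_\alpha$ about the vertices, joined by thin tubes in the $D_\tau$ along the edges.

Over a tube, the sheets around the edge are of the form $(t,w)\mapsto(t,w^m)$. Replace $w^m$ by a map with only simple branch points which agrees with it near the boundary. Over $\partial B_\alpha$, each component of the sheets at $\alpha$ is now a simple branched covering. By the L\"uroth-Clebsch normal form \cite{BE}, its monodromy in suitable generators is a list of transpositions in equal consecutive pairs. Joining the paired points by disjoint arcs parallel to the boundary extends it to a simple branched covering of $B_\alpha$. Use these extensions in place of the old sheets over $B_\alpha$.

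Next connect the components over $B_\alpha$, by cutting two sheets along a small $2$-disc and regluing crosswise. This adds branch circles. We obtain a closed oriented $3$-manifold representing $f_*[z]$. It is connected, because $K$ is connected and each edge lies in a $3$-simplex. It is $C\epsilon$-associative away from a link of simple branching.

\textbf{Step 3: removing the branching.} Near a component of this link the map is $j(t,w^2)$, where $j:S^1\times D^2\to X$ is a $C\epsilon$-associative immersion. We can take the coordinate frame of $j$ orthonormal along the core $\gamma$. Cross product with $\dot\gamma$ makes $\dot\gamma^\perp$ a complex vector bundle, and $\dot\gamma$ together with any complex line spans an associative plane. Along the core, the derivative of $j$ on $D^2$ is $\zeta\mapsto\zeta e+O(\epsilon)|\zeta|$, for a unit field $e$.

Choose a unit field $e'\perp\dot\gamma$, complex orthogonal to $e$. Displace the map by $s\chi(w)\,we'$, where $\chi$ is a cutoff of small support. Where $\chi=1$, the derivative in $w$ becomes
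$$\zeta\longmapsto\zeta\,(2we+se')+O(\epsilon)(|w|+s)|\zeta| ,$$
and the derivative in $t$ is $\dot\gamma+O(\epsilon)$. So the new map is a $C\epsilon$-associative immersion there. Elsewhere the same holds for small $s$, by $C^1$ convergence.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:assoc}]
By lemma \ref{lem:HB} and compactness, there are finitely many $\Theta_i$ whose classes generate a cone with interior $\mathcal C\supset\mathcal N\setminus\{0\}$. Let $z_i$ be their positive cycles. By rational approximation there is also a positive integral cycle $z^*$.

Let $c$ be an integral class with real image $\sum t_i[\Theta_i]$, $t_i\geq0$. By the second item of lemma \ref{lem:complex}, some integral cycle maps to the dual of $c$. All such cycles form a coset of a lattice which spans the space of real cycles null-homologous in $X$. So one of them, $z$, lies within a fixed distance of $\sum t_iz_i$. For all but finitely many $c$ the sum $\sum t_i$ is so large that $z-(N-1)z^*$ is positive. Apply lemma \ref{lem:smooth} to this cycle and to $N-1$ copies of $z^*$.

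If $\psi$ is not tamed, we can take $\mathcal C=H^4(X,\R)$ and include an exact form among the $\Theta_i$. Its coefficient can then be made as large as we like.
\end{proof}

\section{Adapted $G_2$-structures}\label{sec:adapted}

In \ref{ss:frames} we describe a model on $Y\times\R^4$ for which all instantons pulled back from $\R^4$ are exact solutions. In \ref{ss:families} we insert it into $X$, prescribing the interaction between the components of $Y$.

\subsection{Closed frames}\label{ss:frames}

Let $Y$ be a closed oriented $3$-manifold. A \emph{closed frame} is a triple of closed $2$-forms $\beta_a=e^b\wedge e^c$, where $e^a$ is a positive coframe. The dual fields $e_a$ are then divergence free, and
$$\psi_\beta=\vol_4-\sum_a\beta_a\wedge\omega_a$$
is a coclosed $G_2$-structure on $Y\times\R^4$, with metric $\sum(e^a)^2+|dy|^2$. Its wedge product with any anti-self-dual form on $\R^4$ vanishes. The Fueter operator $\mathbf F=\sum I_ae_a$, on $\R^4$-valued functions, is elliptic and self-adjoint. We call $\beta$ \emph{regular} if the kernel of $\mathbf F$ consists of the locally constant functions.

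As in Salamon \cite{Sa}, a small exact perturbation makes $\beta$ regular. Indeed, under the variation $\dot\beta_a=de^a$, the quadratic form $\sum\int\langle v,I_adv\rangle\wedge\beta_a$ of $\mathbf F$ changes by
$$\pm\sum_a\int\langle dv\wedge I_adv\rangle\wedge e^a=\pm\int\big(|dv|^2-|\mathbf Fv|^2\big),$$
so $(*)$ applies.

Closed frames exist by Gromov's convex integration \cite{Gr}, and Lin \cite{Li} found them in every conformal class. We need them to be almost orthonormal and also weakly small. This follows from the standard method of corrugation.

\begin{lemma}\label{lem:corr}
Let $e$ be a positive orthonormal frame on a closed Riemannian $3$-manifold, and $\epsilon,\epsilon'>0$. There are a homotopic orthonormal frame $e'$ and $1$-forms $\vartheta_a$ with $|\vartheta_a|\leq\epsilon'$ and $|d\vartheta_a-\iota_{e'_a}\vol|\leq\epsilon$.
\end{lemma}
\begin{proof}
Let $\nu$ be a unit vector field, and view $\nu^\perp$ as a complex line bundle. Given finitely many unit sections $v$ of it, we claim that for some real function $\theta$ each $e^{i\theta}v$ is within $\epsilon$ of the curl of a field of size at most $\epsilon'$. The lemma follows by rotating the frame first about $e_1$, and then about the new $e_2$.

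Cover the manifold by small balls with bounded overlap, carrying functions $\phi_l$ with $|\nabla\phi_l-\nu|\ll\epsilon$. Let $a_l$ be supported in the $l$-th ball, and equal to a zero of the Bessel function $J_0$ on smaller balls which still cover. Put $\theta_l=a_l\cos(n_l\phi_l)$ and
$$v_l=e^{i(\theta_1+\dots+\theta_l)}\prod_{m>l}J_0(a_m)\,v,\qquad\text{so that } v_0=0 .$$
The mean of $e^{ia\cos t}$ is $J_0(a)$. Hence $v_l-v_{l-1}=h_l(x,n_l\phi_l)$, where $h_l(x,t)\in\nu^\perp$ is periodic of mean zero in $t$, independent of $n_l$, and of length at most $2$. Let $H_l$ be its primitive in $t$ of mean zero. Then
$$\curl\big(n_l^{-1}H_l(x,n_l\phi_l)\times\nu\big)=\nabla\phi_l\times(h_l\times\nu)+O(n_l^{-1}),$$
while $\nu\times(h_l\times\nu)=h_l$. Choose $n_1,n_2,\dots$ large in turn, sum over $l$, and take $\theta=\sum\theta_l$.
\end{proof}

\subsection{Prescribing the interaction}\label{ss:families}

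From now on $N$ and $\mathcal M^+$ are as in lemma \ref{lem:W}.

\begin{definition}\label{def:adapted}
Let $Y\subset X$ be a closed oriented $3$-dimensional submanifold, with components $Y_1,\dots,Y_N$ and a tubular neighbourhood $Y\times B^4$. An affine family $\psi_t$ of cohomologous coclosed structures, with $t$ near $0$ in a finite dimensional space, is adapted to $Y$ if:
\begin{enumerate}
\item $\psi_t=\psi_{\beta(t)}$ on the neighbourhood, and $\beta(0)$ is regular;
\item $\psi_0$ is nondegenerate;
\item the array $M(t)^{ij}_{ab}=B_{\psi_t}\big(\beta_a(t)|_{Y_i},\beta_b(t)|_{Y_j}\big)$ has $M(0)\in\mathcal M^+$, and $t\mapsto M(t)$ is a submersion at $0$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:adapted}
Let $b_1(X)=0$, let $\epsilon$ be small, and let the $Y_j$ be as in proposition \ref{prop:assoc}. They can be deformed into the components of an embedded $C\epsilon$-associative $Y$, of comparable volume, with the following property. For each homotopy class of positive normal framings there is an adapted family in $[\psi]$ inducing it, with $|\psi_0-\psi|\leq C\epsilon$. The constant $C$ is universal.
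\end{proposition}
\begin{proof}
Choose a point of the common disc. By the Poincar\'e lemma, a $C^0$-small exact change makes $\psi$ constant in a chart at this point. By lemma \ref{lem:nondeg} we can also make it nondegenerate, after shrinking the chart. Cutting off a graph function, as in lemma \ref{lem:smooth}, we arrange that all $Y_j$ contain a flat associative disc $\Delta\times\{0\}$ in the chart.

Fix $M^*\in\mathcal M^+$ and distinct points $y_j\in\R^4$. Consider the quadratic form $\int\langle v,\curl v\rangle$ on divergence free fields supported inside $\Delta$. It is nonzero, and changes sign under reflection. Using disjoint supports, we find a finite dimensional subspace on which it is nondegenerate, with as many positive and negative directions as we like. In such a subspace there are linearly independent fields $v^j_a$ with
$$\int\langle v^i_a,\curl v^j_b\rangle=|y_i-y_j|^2(M^*)^{ij}_{ab},\qquad i\neq j .$$
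Let $t$ parametrize their variations in the subspace. The left hand side is then a submersion in $t$. Write $\gamma^j_a(t)$ for the corresponding closed $2$-forms.

Push $Y_j$ so that it contains $\Delta\times\{sy_j\}$, with $s>0$ small. Since $3+3<7$, a generic perturbation fixing these discs makes the union embedded. By lemma \ref{lem:flat}, for small $s$ the array $B_\psi(\gamma^i_a(t),\gamma^j_b(t))$ has the two properties in the third item of definition \ref{def:adapted}. Multiplying the $\gamma$'s by a constant, we may suppose that $|\gamma|\leq\epsilon$.

Along $Y$, a rotation of size $O(\epsilon)$ makes $TY$ associative. An orthonormal normal framing then determines an orthonormal frame of $TY$, for which $\psi=\vol_4-\sum e^{bc}\wedge\omega_a+O(\epsilon)$ along $Y$. Homotopies of this frame lift to homotopies of the framing. Apply lemma \ref{lem:corr}, change the framing accordingly, and set
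$$\beta_a(t)=d\vartheta_a+\gamma^j_a(t)\quad\text{on }Y_j .$$
The kernel of $B_\psi$ is smooth on $Y_i\times Y_j$, so the terms involving $d\vartheta$ are $O(\epsilon')$. For small $\epsilon'$, the array formed from $B_\psi$ and $\beta(t)$ therefore still has the two properties. A further small perturbation makes $\beta(0)$ regular.

On a thin tubular neighbourhood, $\psi_{\beta(t)}-\psi$ is closed and of size $O(\epsilon)$. Its pullback to $Y$ vanishes, so it has a radial primitive $\zeta_t=O(\epsilon|y|)$. Put $\psi_t=\psi+d\big(\chi(|y|/r)\zeta_t\big)$, for a cutoff $\chi$. Then $|\psi_t-\psi|\leq C\epsilon$ uniformly in $r$. By lemma \ref{lem:thin}, $\psi_0$ is nondegenerate for small $r$. Moreover, as $r\to0$, $M(t)$ converges to the array just considered, uniformly for small complex $t$. The Cauchy estimates give $C^1$ convergence, and the third item follows.
\end{proof}

\section{Gauge theory on adapted $G_2$-structures}\label{sec:gluing}

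Let $\psi_t$ be adapted to $Y$. The framing of $Y$ defines a Pontryagin-Thom map $X\to S^4$. Let $P_Y$ be the pullback of the $G$-bundle of charge one; its charge is dual to $[Y]$. The whole of this section is devoted to proving

\begin{theorem}\label{thm:glue}
For each $n$, there are coclosed structures in $[\psi_0]$, arbitrarily $C^0$-close to $\psi_0$, for which $P_Y$ carries $n$ inequivalent, unobstructed $G_2$-instantons with holonomy $G$. Their energy is at least a fixed multiple of $\vol(Y)$.
\end{theorem}

We build approximate solutions in \ref{ss:approx}, prove the linear estimates in \ref{ss:linear}, and solve the equation in \ref{ss:solve}. We always use the metric of $\psi_0$, and $\|\cdot\|$ is the $L^2$ norm.

\subsection{Approximate solutions}\label{ss:approx}

Write $U_r=Y\times B_r$, and fix $R$ so that $U_{4R}$ lies in the tubular neighbourhood. Let $\chi$ be a radial cutoff, equal to $1$ on $U_{3R}$ and supported in $U_{4R}$. The parameters are $p=(\hat y_j,\hat\lambda_j,\rho_j)_{j\leq N}$. They range over a compact set on which the $\rho_jT_a$ span $\fg$. Let $\lambda$ be small and $\lambda_j=\lambda\hat\lambda_j$. Constants will not depend on $\lambda$, $p$ or $t$.

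On the $j$-th tube take the instanton with centre $\lambda\hat y_j$, scale $\lambda_j$ and framing $\rho_j$. Multiply it by $\chi$ in the singular gauge, and extend by the trivial connection. This defines a connection $A_p$ on a bundle isomorphic to $P_Y$. It solves the instanton equation for every $\psi_t$, except on $U_{4R}\setminus U_{3R}$. There, smoothly,
\begin{equation}\label{eq:error}
*(\psi_t\wedge F_{A_p})=-\sum_{j,a}\lambda_j^2\,\mathsf e^j_a\otimes\rho_jT_a+O(\lambda^3),
\end{equation}
where $\mathsf e^j_a$ is the smooth coclosed form given by $*(\psi_t\wedge d(\chi\alpha_a))$ on the $j$-th annulus and by zero elsewhere.

Put $\mathsf w^j_a=L_{\psi_t}^{-1}\mathsf e^j_a$. Since $\int_{S^3}\alpha_a\wedge\omega_b=2\pi^2\delta_{ab}$, on the $j$-th tube we have, as distributions, $L_{\psi_t}(\chi\alpha_a)=\mathsf e^j_a-2\pi^2J_{\beta_a(t)}$. As the tubes are disjoint,
\begin{equation}\label{eq:M}
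\langle\mathsf e^i_a,\mathsf w^j_b\rangle=4\pi^4M(t)^{ij}_{ab},\qquad i\neq j .
\end{equation}

For $S\in\fg$, use $\chi$ to interpolate between the harmonic sections $\xi_S$ on the tubes and the constant $S$ outside them. We keep the name $\xi_S$ for the result, and call $\mathcal S_p$ the space of these sections. Then $\|d_{A_p}\xi_S\|$ is comparable to $\lambda|S|$. The leading term of (\ref{eq:error}) will be cancelled by the $1$-form
$$u_1=\sum_{j,a}\lambda_j^2\,\mathsf w^j_a\otimes\xi_{\rho_jT_a}.$$

Finally we define the approximate kernel. Let $\cO^1$ be the sum over the tubes of the spaces $\chi\cH'$. Let $b^j_S$ be the part of $d_{A_p}\xi_S$ supported in the $j$-th tube; it corresponds to the variation $[S,\rho_j]$ of the framing. Let $\cO^2$ be the orthogonal complement of $d_{A_p}\mathcal S_p$ in the span of the $b^j_S$. Thus $\cO^1$ is identified with the variations of the $(\hat y_j,\hat\lambda_j)$, and $\cO^2$ with the tangent space of $\cR^N/G$. Unit vectors correspond to forms of norm comparable to $\lambda$. Set
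$$\cO_p=\mathcal S_p\oplus d_{A_p}\mathcal S_p\oplus\cO^1\oplus\cO^2 .$$
The summands are orthogonal up to $O(\lambda^2)$. With $L_t=L_{A_p,\psi_t}$, the decay of $\cH$ gives
\begin{equation}\label{eq:almostker}
\|L_to\|\leq C\lambda\|o\|,\qquad o\in\cO_p .
\end{equation}

\subsection{Linear estimates}\label{ss:linear}

Write $L=L_0$ and $\nabla=\nabla_{A_p}$. On $U_{3R}$, express $u=(\xi,a)$ in the coframe $e^a,dy^\mu$, and let $q$ consist of $\xi$ and the $e^a$-components of $a$. There
$$L=D+D_Y+E_0 ,$$
where $D$ acts in the fibres as in \ref{ss:R4}, $D_Y=\sum\gamma_ae_a$ with constant Clifford matrices, and $E_0$ is an endomorphism depending only on the point of $Y$. The operators $D$ and $D_Y$ are symmetric and anticommute. So $\|(D+D_Y)u\|^2=\|Du\|^2+\|D_Yu\|^2$ for $u$ supported in $U_{3R}$. Define
$$[u]=\|u\|+\|Du\|_{U_{2R}}+\|\nabla_Yu\|_{U_{2R}}+\|\nabla_yq\|_{U_{2R}}+\|\nabla u\|_{X\setminus U_R}.$$
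The last identity, (\ref{eq:weitz}) and the uniform elliptic estimate outside $U_{R/2}$ give
\begin{equation}\label{eq:basic}
[u]\leq C(\|Lu\|+\|u\|),\qquad\|\nabla u\|\leq C\lambda^{-1}[u].
\end{equation}

Fix finitely many vector fields on $X$ with the following properties. Three of them equal the $e_a$ on $U_{3R}$, the others vanish on $U_R$, and together they span $TX$ outside $U_{2R}$. Let $\partial^I$ denote iterated covariant derivatives along them. Let $\cD$ and $\cT$ be the completions of the smooth sections for the norms
$$\|u\|_\cD=\sum_{|I|\leq2}[\partial^Iu],\qquad\|u\|_\cT=\sum_{|I|\leq2}\|\partial^Iu\| .$$

\begin{lemma}\label{lem:norms}
We have $\|u\|_\cD\leq C(\|Lu\|_\cT+\|u\|)$ and $\|(L_t-L)u\|_\cT\leq C|t|\|u\|_\cD$. Pointwise products satisfy $\|u\otimes v\|_\cT\leq C\lambda^{-2}\|u\|_\cD\|v\|_\cD$.
\end{lemma}
\begin{proof}
On $U_R$, iterated commutators of $L$ with the vector fields differentiate only along $Y$. Elsewhere they are uniformly bounded operators of first order. So they are controlled by $[\,\cdot\,]$, and the first estimate follows from (\ref{eq:basic}) by induction.

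On the tubes, $\psi_t-\psi_0$ is a sum of terms $\dot\beta_a\wedge\omega_a$. Hence $(L_t-L)u$ involves only $u$, $Du$, $\nabla_Yu$ and $\nabla_yq$. This gives the second estimate.

For the third, on $U_{3R}$ use Leibniz' rule with $H^2(Y)\subset L^\infty(Y)$ and $H^1(Y)\subset L^4(Y)$. In the fibres use Kato's inequality and $H^1\subset L^4$. By (\ref{eq:basic}) each factor costs $\lambda^{-1}$. Outside $U_{2R}$ use the multiplication $H^3\times H^3\to H^2$, which holds in dimension $7$.
\end{proof}

\begin{proposition}\label{prop:inverse}
For small $\lambda$ and $t$, the map $(u,o)\mapsto L_tu-o$ is an isomorphism $(\cD\cap\cO_p^\perp)\times\cO_p\to\cT$, with uniformly bounded inverse.
\end{proposition}
\begin{proof}
By lemma \ref{lem:norms} we may take $t=0$. It suffices to prove that $\|u\|\leq C\|Lu\|$ on $\cO_p^\perp$. Indeed, (\ref{eq:almostker}) gives $\|o\|\leq\|Lu-o\|+C\lambda\|u\|$, and $\|o\|_\cT\leq C\|o\|$. Lemma \ref{lem:norms} then gives the uniform estimate. As $L$ has index zero, the image contains all smooth sections, and so is all of $\cT$.

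Suppose then that $\lambda\to0$ along a sequence, with $u_m\perp\cO_{p_m}$, $\|u_m\|=1$ and $\|Lu_m\|\to0$. By (\ref{eq:basic}), $[u_m]$ is bounded. Let $\zeta$ be a radial cutoff, equal to $1$ on $U_R$ and supported in $U_{2R}$. Apply $\Pi$ in each fibre to get $v_m=\Pi(\zeta u_m)$. Identify the spaces $\cH$ isometrically by translation, scaling and conjugation. Then $v_m$ is bounded in $H^1(Y,\cH)$, so a subsequence converges in $L^2$ to some $v$.

By (\ref{eq:fibre}), $u'_m=u_m-\zeta v_m$ and $\nabla u'_m$ are bounded in $L^2(X)$. By Kato's inequality $u_m'$ is bounded in $L^{14/5}$, so its $L^2$ norm does not concentrate along $Y$. A subsequence thus converges in $L^2$, in the singular gauge. The limit lies in $H^1(X\setminus Y)$ and in the kernel of $L_{\psi_0}$ there. As $Y$ has codimension $4$, it is a solution on all of $X$. By nondegeneracy it is a constant $S\in\fg$.

For smooth $w:Y\to\cH$ we have $L(\zeta w)=\pm\zeta\mathbf Fw+O(\lambda)$ in $L^2$. This concentrates along $Y$, so its pairing with $u'_m$ tends to zero. Hence $\langle Lu_m,\zeta w\rangle\to0$ gives $\int_Y\langle v,\mathbf Fw\rangle=0$. As a module over the $I_a$, the space $\cH$ is a sum of copies of $\R^4$. So regularity implies that $v$ is locally constant. Therefore $u_m=\zeta v+\xi_S+o(1)$ is within $o(1)$ of $\cO_{p_m}$, a contradiction.
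\end{proof}

\subsection{Solving the equation}\label{ss:solve}

\begin{proof}[Proof of theorem \ref{thm:glue}]
\textbf{Step 1: solving modulo the approximate kernel.} Take $\mathcal Q$ and $Q^*$ from lemma \ref{lem:Q}. For $s=(Q_1,\dots,Q_N)$ near $s^*=(Q^*,\dots,Q^*)$ put
$$\psi'=\psi_t+\dot\psi,\qquad\dot\psi=\lambda^{15/4}\sum_jd\big(Q_j(y/\lambda)\,\vol_{Y_j}\big)=O(\lambda^{11/4}).$$
We look for $(\xi,a)=u_1+u_2$ with $u_2\perp\cO_p$, together with $\xi',\xi''\in\mathcal S_p$ and $h\in\cO^1\oplus\cO^2$, such that $A=A_p+a$ satisfies
\begin{equation}\label{eq:main}
d_{A_p}^*a=\xi',\qquad *(\psi'\wedge F_A)+d_A(\xi-\xi'')=h .
\end{equation}
With $o=(\xi',h+d_{A_p}\xi'')\in\cO_p$, this reads
\begin{equation}\label{eq:fixed}
L_tu_2-o+E+*(\dot\psi\wedge F_{A_p})+E'=0,
\end{equation}
where
\begin{align*}
E&=L_tu_1+*(\psi_t\wedge F_{A_p}),\\
E'&=*(\dot\psi\wedge d_{A_p}a)+\tfrac12*(\psi'\wedge[a\wedge a])+[a,\xi]-[a,\xi''] .
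\end{align*}
By (\ref{eq:error}) and the bound on $d_{A_p}\xi_S$, we have $\|E\|_\cT\leq C\lambda^3$. Also $\|\dot\psi\wedge F_{A_p}\|_\cT\leq C\lambda^{11/4}$.

To estimate $E'$, note that $\|u_1\|_\cD\leq C\lambda^2$ and that, pointwise, $|\partial^Iu_1|\leq C\lambda^2$ and $|\partial^I\xi''|\leq C\lambda^{-1}\|o\|$. Consider a ball $\|u_2\|_\cD+\|o\|\leq C\lambda^{11/4}$. By lemma \ref{lem:norms} and (\ref{eq:basic}), on this ball
$$\|E'\|_\cT\leq C\lambda^{7/2},$$
and $E'$ has Lipschitz constant $O(\lambda^{3/4})$. The largest contribution is the term quadratic in $u_2$. By proposition \ref{prop:inverse} and the contraction principle, (\ref{eq:fixed}) has a unique solution in the ball. For fixed $\lambda$ it depends smoothly on $(p,s,t)$. The same estimates hold for $(s,t)$ in a fixed complex neighbourhood of $(s^*,0)$, where the solution is holomorphic.

The solution is also smooth on $X$. Outside $U_{2R}$ it lies in $H^3\subset L^{14}$. On $U_{3R}$ it lies in $H^2(Y,H^1)$. Approximating it by smooth sections shows that multiplication by it, as a map $H^2(Y,H^1)\to H^2(Y,L^2)$, is an arbitrarily small operator plus one of order zero. Difference quotients in $y$ then place it locally in $H^2(Y,H^2)\subset L^{14}$. Since $14>7$, the usual bootstrap applies.

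\textbf{Step 2: the obstruction.} We pair (\ref{eq:fixed}) with $\cO^1$ and $\cO^2$, using (\ref{eq:almostker}). Let $\chi b\in\cO^1$ correspond to a unit variation of $(\hat y_j,\hat\lambda_j)$. Integrating by parts in the fibre,
$$\langle*(\dot\psi\wedge F_{A_p}),\chi b\rangle=\pm\lambda^{15/4}\vol(Y_j)\int_{\R^4}Q_j(y/\lambda)\langle F_I,d_Ib\rangle .$$
The integral is half the variation of $w_{Q_j}$. Hence
\begin{equation}\label{eq:h1}
\langle h,\chi b\rangle=\pm\tfrac12\lambda^{15/4}\vol(Y_j)\,dw_{Q_j}+O(\lambda^4).
\end{equation}

By the Bianchi identity, $b^i_S$ is orthogonal to both $*(\dot\psi\wedge F_{A_p})$ and $*(\psi_t\wedge F_{A_p})$. The $1$-form part of $L_tb^i_S$ is $*(\psi_t\wedge[F_{A_p},\xi_S])$ on the $i$-th tube. So (\ref{eq:error}) gives
$$\langle E,b^i_S\rangle=\langle u_1,L_tb^i_S\rangle=\sum_{j,a,b}\lambda_i^2\lambda_j^2\langle\mathsf e^i_a,\mathsf w^j_b\rangle\big\langle[S,\rho_iT_a],\rho_jT_b\big\rangle+O(\lambda^5).$$
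The terms with $j=i$ cancel, as the first pairing is symmetric in $a,b$ and the second is skew. Put $\hat M^{ij}=\hat\lambda_i^2\hat\lambda_j^2M(t)^{ij}$. By (\ref{eq:M}), if $b\in\cO^2$ corresponds to a unit tangent vector of $\cR^N/G$, then
\begin{equation}\label{eq:h2}
\langle h,b\rangle=2\pi^4\lambda^4\,dW_{\hat M}+O(\lambda^{9/2}).
\end{equation}

Restrict $(\rho_j)$ to a slice for the action of $G$, and divide (\ref{eq:h1}) and (\ref{eq:h2}) by their leading constants. We obtain a map $\Phi_\lambda(p,s,t)$ which vanishes exactly when $h$ does. As $\lambda\to0$ it converges uniformly to
$$\Phi_0=\big(dw_{Q_1},\dots,dw_{Q_N},\ dW_{\hat M}\big).$$
By the Cauchy estimates its derivatives in $(s,t)$ converge too.

The derivatives of $\Phi_0$ in $p$ and in $(s,t)$ are both block triangular. By lemmas \ref{lem:Q} and \ref{lem:W} and definition \ref{def:adapted}, $\Phi_0(\cdot,s^*,0)$ has $n$ nondegenerate zeros at which the derivative in $(s,t)$ is onto. Surround them by small disjoint balls. For small $\lambda$ and all $(s,t)$ near $(s^*,0)$, Brouwer degree gives a zero of $\Phi_\lambda(\cdot,s,t)$ in each ball. Also, $\Phi_\lambda$ is a submersion there. By Sard's theorem we can choose $(s,t)$, arbitrarily near $(s^*,0)$, so that these zeros are nondegenerate.

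At each of them, (\ref{eq:monopole}) shows that $A$ is a $G_2$-instanton for $\psi'$ and that $\xi-\xi''$ is parallel. Since $\|F_A-F_{A_p}\|\to0$, these $n$ instantons have different energy densities and satisfy the energy bound.

\textbf{Step 3: the holonomy.} Suppose the holonomy algebra is proper along a sequence $\lambda\to0$, with $(p,t)$ converging. The orthogonal projections onto it are parallel. So they subconverge on $X\setminus Y$ to a constant projection $\varpi\neq1$ of $\fg$. By interior estimates $u_2=O(\lambda^{11/4})$ in $H^1_{\rm loc}(X\setminus Y)$. Hence, in $L^2_{\rm loc}(X\setminus Y)$,
$$\lambda^{-2}F_A\longrightarrow\sum_{j,a}\hat\lambda_j^2\,d(\mathsf w^j_a-\chi\alpha^j_a)\otimes\rho_jT_a ,$$
where $\alpha_a^j$ is $\alpha_a$ on the $j$-th tube. These $3N$ two-forms are linearly independent, as their singularities show. So $\varpi$ fixes all the $\rho_jT_a$, which span $\fg$. This contradiction shows that the holonomy is $G$ for small $\lambda$. In particular $\xi=\xi''$.

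\textbf{Step 4: unobstructedness.} The linearization of (\ref{eq:main}) in $(u_2,\xi',\xi'',h)$ is onto. By nondegeneracy of the zero, varying $p$ along the solutions of (\ref{eq:main}) produces every value of $\dot h$. Hence every smooth $\fg_P$-valued $1$-form can be written as $*(\psi'\wedge d_A\dot A)+d_A\dot\xi$. A coclosed representative of a class in $H^1_A$ is orthogonal to all such forms, and so vanishes.
\end{proof}

\section{Proofs of the main results and examples}\label{sec:proofs}

\begin{proof}[Proof of theorem \ref{thm:main}]
The main assertion and the first item follow from propositions \ref{prop:assoc} and \ref{prop:adapted} and theorem \ref{thm:glue}, after dividing $\epsilon$ by a constant.

For the second item we use the following classical facts \cite{JW,Mi}.
\begin{itemize}
\item $\pi_4(G)$ is $\Z_2$ for $G=Sp(m)$ and vanishes otherwise.
\item $\pi_6(G)$ vanishes except for $SU(2)$, $SU(3)$ and $G_2$, and $\rho_0$ is always onto on $\pi_6$.
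\item The $J$-homomorphism $\pi_3(SO(4))\to\pi_7(S^4)$ and the boundary map $\pi_7(S^4)\to\pi_6(SU(2))$ of the Hopf bundle are onto.
\end{itemize}
By Poincar\'e duality, our hypotheses give $H^5(X,\pi_4(G))=H^6(X,\pi_5(G))=0$. So any bundle of charge $c$ agrees with $P_Y$ outside a ball, and differs from it by an element of $\pi_6(G)$. Twisting the framing of $Y$ in a disc by an element of $\pi_3(SO(4))$ changes $P_Y$ by the image of that element in $\pi_6(G)$. Hence every bundle of charge $c$ is $P_Y$ for some framing. Proposition \ref{prop:adapted} allows any framing.
\end{proof}

\begin{proof}[Proof of corollaries \ref{cor:dense} and \ref{cor:all}]
If $\psi$ is tamed, then $[\psi]\neq0$ and $\mathcal C$ contains infinitely many integral classes. If not, all classes are allowed. So theorem \ref{thm:main} gives density, and lemma \ref{lem:persist} gives openness.

By the $h$-principle for coclosed $G_2$-structures in a prescribed cohomology class \cite{CN,Ma}, a closed spin $7$-manifold has such a structure with $\psi$ exact. It is not tamed, so both items of theorem \ref{thm:main} apply.
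\end{proof}

\begin{example}
Let $(X,\varphi)$ be any compact, simply connected manifold with holonomy $G_2$, and let $m\geq3$. Take any $SU(m)$-bundle whose $c_2$ is large and close in direction to $[\psi]$. It carries irreducible, unobstructed $G_2$-instantons for some $\psi'\in[\psi]$ which is still tamed by the original $\varphi$. This holds also in the stronger sense of \cite{DS}, which is a $C^0$-open condition. As $\psi'$ varies in a fixed small neighbourhood of $\psi$, the energy of these instantons is bounded, but their number is not.
\end{example}

\begin{example}
Let $X_{k,l}$ be an Aloff-Wallach space with $k,l$ coprime. It is simply connected and $H^4(X_{k,l},\R)=0$, so no coclosed structure on it is tamed. Every $SU(m)$-bundle, $m\geq3$, thus carries irreducible, unobstructed $G_2$-instantons of arbitrarily large energy, for structures arbitrarily $C^0$-close to any of those in \cite{BO}. For $SU(2)$, every value of $c_2$ occurs. Similarly, on any homotopy $7$-sphere the conclusion holds for every $G$, every $G$-bundle and every coclosed structure.
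\end{example}

\section{Questions for further work}

\begin{enumerate}
\item Is the set in corollary \ref{cor:dense} dense in the $C^\infty$ topology? Does it contain all structures with holonomy $G_2$?
\item The energy identity forces the charge to be nonnegative only on the taming forms of \cite{DS}, which satisfy a stronger condition than ours. Which of the charges allowed by this inequality, but lying outside $\mathcal N$, occur?
\item Can theorem \ref{thm:main} be extended to $b_1(X)>0$, to the remaining $Sp(m)$-bundles, and to $SO(3)$-bundles with $w_2\neq0$?
\end{enumerate}

\end{document}
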